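\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\Z{{\bf Z}}
\def\J{{\cal J}}
\def\D{{\cal D}}
\def\ep{\epsilon}
\def\pa{\partial}
\def\hb{\hfill\vrule height0.18cm width0.14cm}
\numberwithin{equation}{section}

\title{Elliptic and partially hyperbolic closed characteristics on compact convex hypersurfaces in ${\bf R}^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it Let $\Sigma$ be a smooth non-degenerate compact convex, or dynamically convex, hypersurface in $\R^{2n}$ with finitely many closed characteristics. Conjecturally all of them are elliptic. This is known for $n\le3$, while for $n\ge 4$ only two of them were known to be elliptic. We prove that all of them are elliptic when $n=4$, and that at least four are elliptic for every $n\ge4$. We also show that for $n\geq3$ a non-degenerate dynamically convex hypersurface has infinitely many closed characteristics as soon as one of them has at most one pair of transverse Floquet multipliers on the unit circle. The proofs use the nonlinear dynamics near a partially hyperbolic closed characteristic, through its Birkhoff normal form and a one-sided energy estimate for Floer cylinders.}
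\end{abstract}

\section{Introduction and main results}

Let $\Sigma$ be a $C^\infty$ compact hypersurface in $\R^{2n}=\C^n$, $n\ge2$, bounding a domain $U$ which is strictly star-shaped with respect to the origin. Let $\rho$ be the function which is positively homogeneous of degree two and equal to $1$ on $\Sigma$. A {\it closed characteristic} $(\tau,x)$ on $\Sigma$ is a solution of
\begin{equation}\label{1.1}
\dot x(t)=i\nabla\rho(x(t)),\qquad x(t)\in\Sigma,\qquad x(\tau)=x(0),\quad\tau>0.
\end{equation}
The vector field in (\ref{1.1}) is the Reeb field $R$ of the contact form $\lambda=\frac12\, ix\cdot dx$ on $\Sigma$. We call $(\tau,x)$ {\it prime} if $\tau$ is its minimal period, and write $x^k$ for the iterate $(k\tau,x)$. The set of prime closed characteristics, taken up to time shift, is denoted by $\J(\Sigma)$.

The {\it Floquet multipliers} of $x$ are the number $1$, counted twice, and the $2n-2$ eigenvalues of the linearized Poincar\'e map, which we call {\it transverse}. The {\it elliptic height} $e(x)$ is the number of Floquet multipliers on the unit circle, counted with multiplicity. We call $x$ {\it elliptic} if $e(x)=2n$, {\it hyperbolic} if $e(x)=2$, and {\it partially hyperbolic} in the remaining cases. The hypersurface is {\it non-degenerate} if no transverse multiplier of any closed characteristic is a root of unity. It is {\it dynamically convex} if the Conley--Zehnder index satisfies $\mu(x)\ge n+1$ for all closed characteristics $x$. We write $\D(2n)$ for the set of smooth non-degenerate dynamically convex hypersurfaces. Every smooth non-degenerate convex hypersurface with positive curvature belongs to $\D(2n)$, cf.\ \cite{HWZ,LoZ}.

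Ekeland asked whether every compact convex hypersurface has an elliptic closed characteristic, cf.\ \cite{Eke}. Dell'Antonio, D'Onofrio and Ekeland \cite{DDE} found one when $\Sigma=-\Sigma$, and Liu, Wang and Zhang \cite{LWZ} did so for a large class of cyclic symmetries. When $^\#\J(\Sigma)<\infty$, much more is expected: {\it all} closed characteristics should be elliptic, and even irrationally elliptic, cf.\ \cite{WHL} and Conjecture 2 of \cite{LiO}. Under this finiteness assumption Long and Zhu \cite{LoZ} obtained one elliptic closed characteristic in 2002, Wang, Hu and Long \cite{WHL} treated $\R^4$ in 2007, and Hu and Ou \cite{HuO} obtained two in every dimension. In 2026 Liu and Ou \cite{LiO} found three in the non-degenerate case in $\R^6$. Duan and Qi \cite{DuQ} and \c{C}ineli, Ginzburg and G\"urel \cite{CGG2} then showed that all closed characteristics are elliptic when $\Sigma\in\D(6)$ and $^\#\J(\Sigma)<\infty$. For $n\ge4$ the best known lower bound is two, cf.\ \cite{CGG2}.

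In this paper we settle the question of ellipticity in $\D(8)$, and improve the bound in all higher dimensions.

\medskip
{\bf Theorem 1.1.} {\it Let $\Sigma\in\D(8)$ and $^\#\J(\Sigma)<\infty$. Then every closed characteristic on $\Sigma$ is elliptic. Consequently $^\#\J(\Sigma)=4$.}

\medskip
{\bf Theorem 1.2.} {\it Let $n\ge4$, $\Sigma\in\D(2n)$ and $^\#\J(\Sigma)<\infty$. Then at least four elements of $\J(\Sigma)$ are elliptic.}

\medskip
Ginzburg and G\"urel \cite{GG1} discovered that a hyperbolic periodic orbit can force infinitely many periodic orbits. The version for dynamically convex Reeb flows is due to \c{C}ineli, Ginzburg, G\"urel and Mazzucchelli \cite{CGGM}. We extend it to the first partially hyperbolic case.

\medskip
{\bf Theorem 1.3.} {\it Let $n\ge3$ and $\Sigma\in\D(2n)$. If some closed characteristic $x$ on $\Sigma$ has $e(x)\le4$, then $^\#\J(\Sigma)=\infty$.}

\medskip
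Periods and indices alone cannot give these results. Take the ellipsoid in $\R^8$ with frequencies $1+j\beta$, $1\le j\le4$, where $\beta>0$ is irrational. Its second closed characteristic has two rotation numbers whose sum is an integer. The four corresponding multipliers can be moved off the unit circle without changing the index of any iterate. Moreover, it is shown in \cite{CGG2} that the known index constraints allow a fifth, non-elliptic, closed characteristic in $\R^8$.

As in \cite{GG1,CGGM}, we produce Floer cylinders of small energy and contradict their existence by a lower bound. The bound in those papers needs an orbit that is isolated as an invariant set, which a partially hyperbolic orbit need not be. Our substitute applies to iterates $x^k$ whose elliptic directions have all turned slightly past a full rotation, or all slightly short of one. We first show, by an argument of Birkhoff--Lewis type (cf.\ \cite{Mos}), that finiteness forces the normal form of $x$ in the elliptic directions to be linear to every order. We then show that cylinders leaving $x^k$ {\it in one direction of the action} have energy larger than any negative power of $k$.

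We do not prove that the linearized Poincar\'e maps are semisimple, which is part of irrational ellipticity. We also leave open the degenerate case, and the ellipticity of the remaining closed characteristics for $n\ge5$.

Section 2 collects the facts we need on iterated indices. Section 3 treats the normal form and Section 4 the energy estimate. Theorems 1.1--1.3 are proved in Section 5. From now on we assume
$$\Sigma\in\D(2n),\qquad \J(\Sigma)=\{x_1,\dots,x_m\},$$
and $\tau_i$ denotes the minimal period of $x_i$.

\section{Index iteration and common recurrence}

Put $((t))=t-\lfloor t\rfloor-\frac12$. A prime closed characteristic $x$ with $e(x)=2c+2$ has $c$ {\it rotation numbers} $\theta_1,\dots,\theta_c\in(0,1)$. They are irrational, and the $e^{2\pi i\theta_j}$ are its Krein-positive transverse multipliers on the unit circle. If $\hat\mu$ denotes the mean index, then
\begin{equation}\label{2.1}
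\mu(x^k)=k\hat\mu(x)-2\sum_{j=1}^c((k\theta_j)),\qquad k\ge1,
\end{equation}
cf.\ \cite{Lon} or Section 2.1 of \cite{CGG2}. We call $x$ {\it alternating} if the parity of $\mu(x^k)$ alternates with $k$. Such an $x$ has a multiplier in $(-1,0)$, so it is not elliptic. The even iterates of alternating closed characteristics are {\it bad}, and all other iterates are {\it good}.

We use the following results of \c{C}ineli, Ginzburg and G\"urel. Parts (i)--(iv) are proved in \cite{CGG1} and are summarized in Section 2.2 of \cite{CGG2}. Part (v) is Theorem A of \cite{CGG2}.

\medskip
{\bf Theorem 2.1.} {\it (i) The filtered symplectic homology satisfies $\dim SH^t(U;\Z_2)=1$ for all $t>0$.

(ii) Each of $n+1,n+3,\dots$ is the index of exactly one good iterate, and good iterates have no other indices.

(iii) The ratio $\hat\mu(x_i)/\tau_i$ does not depend on $i$, and $\tau_i/\tau_j$ is irrational for $i\ne j$.

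(iv) If $y,y'$ are two iterates, good or bad, and $\hat\mu(y)>\hat\mu(y')$, then $\mu(y)\ge\mu(y')$.

(v) Exactly $n$ of the $x_i$ are non-alternating, and at most $\max\{0,n-3\}$ are alternating.}

\medskip
We rescale $\Sigma$ so that $\hat\mu(x_i)=\tau_i$ for all $i$. By (iii), different iterates have different periods. Let $\theta_{i,j}$ be the rotation numbers of $x_i$. The next lemma is the common index jump of \cite{LoZ}, with a rate.

\medskip
{\bf Lemma 2.2.} {\it There are constants $C,D\geq1$ and an infinite set ${\cal R}$ of positive even integers with the following property. For $d\in{\cal R}$ there are even integers $k_i$ and real numbers $\ep_{i,j}\equiv k_i\theta_{i,j}\pmod 1$ such that
\begin{equation}\label{2.2}
|k_i\tau_i-d|\le Cd^{-1/D},\qquad 0<|\ep_{i,j}|\le Cd^{-1/D},
\end{equation}
\begin{equation}\label{2.3}
\mu(x_i^{k_i})=d+\sum_j{\rm sgn}\,\ep_{i,j}.
\end{equation}
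Moreover, each of $d-n+1,\,d-n+3,\dots,d+n-1$ is the index of a good iterate of the form $x_i^{k_i}$.}

{\bf Proof.} Let $D$ be the total number of the reals $1/\tau_i$ and $\theta_{i,j}/\tau_i$. By Dirichlet's theorem, for infinitely many $Q$ the products of all these reals with $Q$ are within $Q^{-1/D}$ of integers. Let $d=2Q$, and let $k_i/2$ be the integer nearest to $Q/\tau_i$. This gives (\ref{2.2}).

For large $d$, formula (\ref{2.1}) gives (\ref{2.3}) and $\mu(x_i^{k_i\pm1})=d\pm\mu(x_i)$, because in each case the two sides are integers whose difference tends to $0$. By dynamical convexity and Theorem 2.1(iv), $|\mu(x_i^k)-d|\ge n+1$ for all $k\ne k_i$. The last assertion now follows from Theorem 2.1(ii). \hb

\medskip
The following lemma is needed only for Theorem 1.1. Similar statements appear in \cite{GG2,CGG2}.

\medskip
{\bf Lemma 2.3.} {\it Let $\Gamma$ be a finite multiset of irrational elements of $\R/\Z$. If $\sum_{\gamma\in\Gamma}((k\gamma))$ is an affine function of $k\ge1$, then $\Gamma$ splits into pairs $\{\gamma,-\gamma\}$.}

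{\bf Proof.} The sum is bounded, hence constant. Remove pairs $\{\gamma,-\gamma\}$, which contribute zero, until none is left, and suppose that $\Gamma$ is still non-empty. Some $\gamma_0\in\Gamma$ is not of the form $l\gamma$ with $\gamma\in\Gamma$ and $|l|\ge2$, since otherwise a cycle of such relations would produce a rational element.

Approximate $((\cdot))$ in $L^1$ by trigonometric polynomials and use the equidistribution of $k\gamma$. This shows that the mean value over $k$ of $((k\gamma))e^{-2\pi ik\gamma_0}$ is $i/(2\pi l)$ if $\gamma_0=l\gamma$ for an integer $l$, and is $0$ otherwise. So only the copies of $\gamma_0$ contribute, and the mean value of $e^{-2\pi ik\gamma_0}\sum_\gamma((k\gamma))$ is not zero. This is impossible for a constant sum. \hb

\section{Normal form near a closed characteristic}

Fix a prime closed characteristic $(\tau,x)$ with rotation numbers $\theta=(\theta_1,\dots,\theta_c)$. The case $c=0$ is allowed. We write $e^{2\pi i\theta\phi}$ for the diagonal matrix with entries $e^{2\pi i\theta_j\phi}$. The standard symplectic form and complex structure on $\C^{n-1}$ and its factors are denoted by $\omega_0$ and $J_0=i$.

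\medskip
{\bf Lemma 3.1.} {\it Assume that $\theta_j+\theta_l\notin\Z$ for all $j,l$, and let $N\ge3$. There are a unitary involution $\sigma$ of $\C^{n-1-c}$ and smooth coordinates
$$(\phi,v),\qquad v=(w,y)\in\C^c\times\C^{n-1-c},\qquad(\phi+1,w,y)\sim(\phi,w,\sigma y),$$
on a neighborhood of $x$ in $\Sigma$, such that $x(t)=(t/\tau,0)$, $d\lambda=\omega_0+d\phi\wedge dK$, and
\begin{equation}\label{3.1}
K(\phi,v)=\pi\sum_j\theta_j|w_j|^2+\tfrac12Sy\cdot y+F(e^{-2\pi i\theta\phi}w)+K_1(\phi,v)+O(|v|^{N+1}).
\end{equation}
Here $S$ is a constant real symmetric matrix, and $J_0S$ has no eigenvalue in $i\R$. The real polynomial $F$ has terms of degrees $3,\dots,N$ and is invariant under $e^{2\pi i\theta}$. The function $K_1$ is a polynomial in $v$ whose terms have total degree at least three, and degree at least two in $y$.}

{\bf Proof.} By the assumption, the multipliers on the unit circle are Krein-definite. Hence the linearized Poincar\'e map is symplectically conjugate to $e^{2\pi i\theta}\oplus M$ with $M$ hyperbolic. Let $\sigma$ be $-1$ on the generalized eigenspaces of $M$ for negative eigenvalues, and $+1$ on the others. In a suitable symplectic basis $\sigma$ is unitary, and the principal logarithm of $\sigma M$ has the form $J_0S$ and commutes with $\sigma$.

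Choose the corresponding Floquet frame along $x$, and apply Darboux's theorem with parameter $\phi$ to a family of transverse discs. Since $d\lambda$ is closed, it takes the form $\omega_0+d\phi\wedge dK$, where $K=O(|v|^2)$ has the quadratic part $K_2$ shown in (\ref{3.1}). The characteristics, parametrized by $\phi$, solve $dv/d\phi=X_K:=J_0\nabla_vK$.

Now normalize the terms of degree $p=3,\dots,N$ in turn. The time-one map of a Hamiltonian $\chi(\phi,v)$, homogeneous of degree $p$ in $v$, changes the terms of degree $p$ by $\pm(\pa_\phi+L)\chi$, where $L$ is differentiation along $X_{K_2}$. It leaves the lower terms unchanged. On polynomials of degree one in $y$, the operator $L$ has no eigenvalue in $i\R$. So the homological equation has a unique bounded solution, which has the required periodicity, and these terms can be removed.

Write the terms independent of $y$ as polynomials in $\hat w=e^{-2\pi i\theta\phi}w$. Then $\pa_\phi+L$ acts as $\pa_\phi$ on the coefficients. The coefficient of a monomial which is not invariant under $e^{2\pi i\theta}$ can be removed. The coefficient of an invariant monomial can be replaced by its mean. \hb

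\medskip
{\bf Proposition 3.2.} {\it Suppose that there is a sequence of integers $k$ along which $k\theta_j\equiv\ep_j\pmod1$, where the $\ep_j$ tend to $0$ and are all positive or all negative. Then $\theta_j+\theta_l\notin\Z$ for all $j,l$, and $F=0$ in (\ref{3.1}) for every $N$.}

{\bf Proof.} We may assume $c\ge1$. The first assertion holds because $\ep_j+\ep_l$ is small and non-zero. Suppose that $F\ne0$, and let $F_p$, $3\le p\le N$, be its non-zero homogeneous part of lowest degree. We shall find infinitely many closed characteristics near $x$.

{\bf Step 1.} {\it Choice of iterates.} Let $T$ be the closure of $\Z\theta$ in $(\R/\Z)^c$. Near $0$ the closed subgroup $T$ coincides with its Lie algebra. So this Lie algebra contains a vector $a$ with all $a_j>0$. Put $Q(z)=\pi\sum a_j|z_j|^2$, and choose a sign $\varsigma=\pm1$ such that $\varsigma F_p$ takes a negative value. The large positive multiples of $\theta$ are dense in $T$. Hence there are sequences $k\to\infty$ and $\delta\to0^+$ with
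$$k\theta\equiv\varsigma\delta(a+o(1))\pmod{\Z^c}.$$
Define $\ell>0$ by $k\ell^{p-2}=\delta$, so that $\ell\to0$.

{\bf Step 2.} {\it Rescaling.} The periodic system $dv/d\phi=X_K$ has a local center manifold $y=Y(\phi,w)$ of any prescribed finite smoothness. Since $\nabla_yK(\phi,w,0)=O(|w|^N)$, we have $Y=O(|w|^N)$, cf.\ \cite{Car}. On this manifold
$$\frac{d\hat w}{d\phi}=i\nabla F_p(\hat w)+O(|\hat w|^p),$$
and the derivative of the remainder is $O(|\hat w|^{p-1})$, uniformly in $\phi$. Let $\psi$ be the Poincar\'e map on the center manifold, in the coordinate $w$, and put $g(z)=\ell^{-1}\psi^k(\ell z)$. Integrating over $0\le\phi\le k$, we obtain
\begin{equation}\label{3.2}
g(z)=z+\delta\big(i\nabla G(z)+o(1)\big),\qquad G=\varsigma Q+F_p,
\end{equation}
in $C^1$ on bounded sets. The orbit segments involved stay within distance $O(\ell)$ of $x$.

The map $\psi$ preserves a symplectic form which equals $\omega_0$ at the origin. Pass to a $C^2$ Darboux chart tangent to the identity. After rescaling by $\ell$, this chart tends to the identity in $C^2$. So (\ref{3.2}) remains true, and now $g$ preserves $\omega_0$. On any fixed ball it therefore has a generating function $G_k$,
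$$g(z)-z=i\delta\,\nabla G_k\big(\tfrac12(z+g(z))\big),\qquad G_k(0)=0,$$
and $G_k\to G$ in $C^2$.

{\bf Step 3.} {\it A non-zero critical point.} Let $m_0<0$ be the minimum of $\varsigma F_p$ on $\{Q=1\}$, and put $Z=\{z: Q(z)=1,\ \varsigma F_p(z)\le m_0/2\}$. For $z\in Z$, the function $t\mapsto\varsigma G(tz)=t^2-t^p|F_p(z)|$ has a non-degenerate maximum at a point of a fixed compact subset of $(0,\infty)$. The maximum value is a positive constant times $|F_p(z)|^{-2/(p-2)}$. As a function of $z\in Z$, it attains its minimum only in the interior of $Z$ relative to $\{Q=1\}$.

For large $k$ the radial maximum persists for $\varsigma G_k$, and its value again attains its minimum over $Z$ at an interior point. This gives a critical point of $G_k$ which is bounded and bounded away from $0$, and hence a non-zero fixed point of $g$. We obtain closed characteristics different from $x$ within distance $O(\ell)$ of $x$. Since $\ell\to0$, this contradicts $^\#\J(\Sigma)<\infty$. \hb

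\section{Floer cylinders and a one-sided energy estimate}

We keep $x$ and the coordinates of Lemma 3.1, and identify $\R^{2n}\setminus\{0\}$ with $\Sigma\times(0,\infty)$ by means of the Liouville flow and $\rho$. The form $\Pi=dv-X_K\,d\phi$ vanishes on $R$ and $\pa_\rho$, and satisfies $\Pi^*\omega_0=d\lambda$ on $\Sigma$. So it maps the contact structure $\xi$ symplectically onto $\C^{n-1}$. Fix a compatible almost complex structure $J$ on $\R^{2n}$ which on $\{\rho\ge1\}$ is invariant under the Liouville flow, preserves $\xi$, and sends $\rho\pa_\rho$ to $R$. We choose it so that near $x$
\begin{equation}\label{4.1}
\Pi\circ J=J_0\circ\Pi .
\end{equation}
Let $H=f(\rho)$, where $f$ is smooth, $f=0$ on $[0,1]$, $f''>0$ on $(1,3)$, $f'(2)=\tau$, and $f'=\kappa$ on $[3,\infty)$. We choose $\kappa$ so that no integer multiple of $\kappa$ is a period on $\Sigma$.

The Hamiltonian vector field of $H$ is $f'(\rho)R$. Each closed characteristic of period $A<k\kappa$, prime or iterated, gives a circle of $k$-periodic orbits of $H$ on the level where $kf'(\rho)=A$. Their action is ${\cal A}_k(A)=k(\rho f'(\rho)-f(\rho))$, and $d{\cal A}_k/dA=\rho\in(1,3)$. The circle given by $x^k$ lies on $\{\rho=2\}$.

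By a {\it connecting cylinder} we mean a solution $u:\R\times\R/k\Z\to\{\rho\le3\}$ of Floer's equation
\begin{equation}\label{4.2}
\pa_su+J\big(\pa_tu-f'(\rho)R\big)=0
\end{equation}
whose loops $u(s,\cdot)$ approach two different circles as $s\to-\infty$ and $s\to+\infty$. The action increases with $s$, and the energy $E(u)=\iint|\pa_su|^2$ is the difference of the two actions. When $E(u)$ is small we have the standard estimate
\begin{equation}\label{4.3}
\sup|\pa_su|\le CE(u)^{1/4},
\end{equation}
cf.\ \cite{Sal,GG1}. It is local on the cylinder, so it is uniform in $k$. Here and below $C$ denotes constants independent of $k$ and $u$.

\medskip
{\bf Lemma 4.1.} {\it Let $A<A'<k\kappa$ be two consecutive periods on $\Sigma$. Then there is a connecting cylinder $u$ from the circle of period $A$ at $s=-\infty$ to the circle of period $A'$ at $s=+\infty$, and $E(u)\le3(A'-A)$.}

{\bf Proof.} We use coefficients in $\Z_2$. If $t\in(0,k\kappa)$ is not a period, the Floer homology of $kH$ below the level ${\cal A}_k(t)$ is isomorphic to $SH^t(U)$, cf.\ Section 3 of \cite{CGGM}. By Theorem 2.1(i) it has dimension one. By the long exact sequence, the Floer homology of an action window containing only the critical values ${\cal A}_k(A)$ and ${\cal A}_k(A')$ has dimension at most two.

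Each of these two levels contains a single Morse--Bott circle, whose local Floer homology has dimension two by \cite{CFHW}. Suppose there is no connecting cylinder between the circles. By the maximum principle and Floer compactness, after a small generic perturbation of $H$ and $J$ there is no trajectory between the two levels either. The homology of the window then has dimension four, a contradiction. The energy bound follows from $d{\cal A}_k/dA<3$. \hb

\medskip
{\bf Proposition 4.2.} {\it Let $0<\alpha\le1$ and $N\ge2+56/\alpha$, and assume that $F=0$ in (\ref{3.1}). Write $k\theta_j\equiv\ep_j\pmod1$ with $|\ep_j|\le1/2$. For every sufficiently large even $k$ the following hold.

(i) If all $\ep_j>0$, then no connecting cylinder with $E(u)\le k^{-\alpha}$ approaches the circle of $x^k$ as $s\to-\infty$.

(ii) If all $\ep_j<0$, then no connecting cylinder with $E(u)\le k^{-\alpha}$ approaches the circle of $x^k$ as $s\to+\infty$.}

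{\bf Proof.} We prove (i). The proof of (ii) is the same, with $s$ reversed and the positive and negative spectral subspaces exchanged. Suppose that $u$ is such a cylinder, and put $r=k^{-\alpha/8}$. Then
\begin{equation}\label{4.4}
E(u)\le r^8,\qquad|\pa_su|\le Cr^2,\qquad r^{N-2}\le k^{-7},\qquad k^{-1}\le r^8 .
\end{equation}
Let $s_0$ be the largest number such that $u$ maps $\Omega=(-\infty,s_0]\times\R/k\Z$ into the tube
$${\cal T}=\{|v|\le r,\ |\rho-2|\le r\}.$$
We have $s_0<\infty$. Indeed, for large $k$ the tube contains no closed characteristics other than the iterates of $x$, so otherwise both ends of $u$ would be $x^k$. We shall show that $u(s_0,\cdot)$ lies in the interior of ${\cal T}$, which is a contradiction.

{\bf Step 1.} {\it The equations in the tube.} Regard $\phi,w,y,\rho$ as functions of $(s,t)$. Then $\phi(s,t+k)=\phi(s,t)+k$, and $v$ is $k$-periodic in $t$ because $k$ is even. Equation (\ref{4.2}) reads $\pa_tu=f'(\rho)R+J\pa_su$. Hence
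\begin{equation}\label{4.5}
|\pa_s\phi|+|\nabla\rho|\le C|\pa_su|,\qquad
\pa_t\phi=f'(\rho)/\tau+O(|v|+|\pa_su|)=1+O(r),
\end{equation}
and $\Pi\pa_tu=J_0\Pi\pa_su$ by (\ref{4.1}). Since $F=0$,
$$X_K=\big(2\pi i\theta w+O(|y|^2+|v|^N),\ J_0Sy+O(|y||v|+|v|^N)\big).$$
Put $\hat w=e^{-2\pi i\theta\phi}w$ and substitute $dv=\Pi+X_Kd\phi$. We get
\begin{eqnarray}
|\pa_s\hat w+i\pa_t\hat w|&\le&C(|y|^2+|v|^N),\label{4.6}\\
|\pa_sy+J_0(\pa_ty-J_0Sy)|&\le&C(r|y|+|v|^N),\label{4.7}\\
|\nabla\hat w|&\le&C(|\pa_su|+|y|^2+|v|^N),\label{4.8}\\
|\pa_ty-J_0Sy|&\le&C(|\pa_su|+r|y|+|v|^N).\label{4.9}
\end{eqnarray}

{\bf Step 2.} {\it We claim that $\iint_\Omega|v|^N\le r^8$.} Let $\|\cdot\|$ be the norm of $L^2(0,k)$. The components of $\hat w$ satisfy $\hat w_j(s,t+k)=e^{-2\pi i\ep_j}\hat w_j(s,t)$. With these boundary conditions, the self-adjoint operator $L_c=-i\pa_t$ has the eigenvalues $2\pi(l-\ep_j)/k$, $l\in\Z$. None of them is zero. Since $0<\ep_j\le1/2$, {\it every positive eigenvalue is at least $\pi/k$}.

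The operator $L_h=-J_0\pa_t-S$ on $k$-periodic functions is also self-adjoint. As $J_0S$ is hyperbolic, there is $\gamma>0$, independent of $k$, such that
\begin{equation}\label{4.10}
\|L_hy\|\ge\gamma\|y\|,\qquad \sup_t|L_hy|\ge\gamma\sup_t|y|.
\end{equation}
Let $\hat w_\pm$ and $y_\pm$ be the positive and negative spectral parts for $L_c$ and $L_h$. Define
$$\Theta(s)=\|\hat w_+\|^2-\|\hat w_-\|^2+k^4(\|y_+\|^2-\|y_-\|^2),\qquad M(s)=\|\hat w\|^2+k^4\|y\|^2,$$
and put $r_s=\max_t|v(s,t)|\le r$. By (\ref{4.6}) and (\ref{4.7}),
$$\|\pa_s\hat w-L_c\hat w\|\le Cr_s\|y\|+Cr_s^{N-1}\|\hat w\|,\qquad
\|\pa_sy-L_hy\|\le Cr\|y\|+Cr_s^{N-1}\|\hat w\|.$$
Using $\|y\|\|\hat w\|\le k^{-2}M$ and (\ref{4.4}), we obtain for large $k$
\begin{equation}\label{4.11}
\Theta'\ge2\langle|L_c|\hat w,\hat w\rangle+\gamma k^4\|y\|^2-Cr_sk^{-2}M .
\end{equation}
As $s\to-\infty$, both $r_s$ and $\Theta$ tend to $0$. Since $L_c$ is invertible, (\ref{4.11}) gives $\Theta'\ge0$, and therefore $\Theta\ge0$, near $s=-\infty$.

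Next, $2(\|\hat w_+\|^2+k^4\|y\|^2)\ge M+\Theta$. So for all $s\le s_0$, (\ref{4.11}) gives
$$\Theta'\ge\frac\pi k(M+\Theta)-Ck^{-2}M\ge\frac{\pi\Theta+M}k .$$
It follows that $\Theta\ge0$ on all of $(-\infty,s_0]$, and then
$$\iint_\Omega|v|^2\le\int_{-\infty}^{s_0}M\,ds\le k\Theta(s_0)\le kM(s_0)\le k^6 .$$
Thus $\iint_\Omega|v|^N\le r^{N-2}k^6\le r^8$.

{\bf Step 3.} {\it Bounds on $y$ and on oscillations.} By (\ref{4.9}), (\ref{4.10}), (\ref{4.4}) and Step 2,
\begin{equation}\label{4.12}
\sup_\Omega|y|\le Cr^2,\qquad\iint_\Omega|y|^2\le Cr^8 .
\end{equation}
Let $g$ be either $\hat w$ or $\rho$. By (\ref{4.5}) and (\ref{4.8}), we have $|\nabla g|\le Cr^2$ and $\iint_\Omega|\nabla g|^2\le Cr^8$.

The Poincar\'e inequality in the plane is scale invariant. So the averages of $g$ over two nested squares, whose sides have ratio at most two, differ by at most $Cr^4$. Any point of $[s_0-k,s_0]\times[0,k]$ lies in a unit square which is joined to the whole square by a chain of $O(\log k)$ such squares. Therefore
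\begin{equation}\label{4.13}
|g(s_0,t)-g(s_0,t')|\le C(r^4\log k+r^2)\le Cr^2,\qquad t,t'\in[0,k].
\end{equation}

{\bf Step 4.} {\it The slow modes.} Put $m_j(s)=\frac1k\int_0^k\hat w_j(s,t)e^{2\pi i\ep_jt/k}\,dt$. By (\ref{4.6}),
$$\Big|m_j'+\frac{2\pi\ep_j}km_j\Big|\le\frac Ck\int_0^k(|y|^2+|v|^N)\,dt .$$
We have $\ep_j>0$ and $m_j(-\infty)=0$. So Step 2 and (\ref{4.12}) give $|m_j(s_0)|\le Cr^8$. The average of $e^{2\pi i\ep_jt/k}$ over $[0,k]$ has modulus at least $2/\pi$. Together with (\ref{4.13}) and (\ref{4.12}), this gives $|v(s_0,t)|\le Cr^2$ for all $t$.

Finally, $\pa_t\phi(s_0,t)=1$ for some $t$. At that point (\ref{4.5}) gives $|f'(\rho)-\tau|\le Cr^2$, so $|\rho-2|\le Cr^2$. By (\ref{4.13}) the same bound holds on the whole loop. For large $k$ the loop $u(s_0,\cdot)$ thus lies in the interior of ${\cal T}$, as was to be shown. \hb

\section{Proof of the main results}

All three theorems follow from the next statement, in which we use the notation of Lemma 2.2.

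\medskip
{\bf Proposition 5.1.} {\it If $x_i$ is not elliptic, then for all sufficiently large $d\in{\cal R}$ the numbers $\ep_{i,j}$ include both a positive and a negative one.}

{\bf Proof.} Write $x=x_i$, $k=k_i$ and $e(x)=2c+2$, so that $c\le n-2$. Suppose that all $\ep_{i,j}$ are positive for infinitely many $d\in{\cal R}$. This includes the case $c=0$. Take $\alpha=1/(2D)$ and $N\ge2+56/\alpha$. By Proposition 3.2, the coordinates of Lemma 3.1 exist and $F=0$.

By (\ref{2.3}), $\mu(x^k)=d+c<d+n-1$. By Lemma 2.2 some $x_l^{k_l}$ has index $d+n-1$, and by Theorem 2.1(iv) its period is larger than $A=k\tau_i$. Hence by (\ref{2.2}) the first period $A'$ after $A$ satisfies $A'-A\le2Cd^{-1/D}$. Lemma 4.1 gives a connecting cylinder which approaches $x^k$ as $s\to-\infty$ and has energy at most $6Cd^{-1/D}$. For large $d$ this is less than $k^{-\alpha}$, contrary to Proposition 4.2(i).

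If all $\ep_{i,j}$ are negative for infinitely many $d$, we argue in the same way with the index $d-n+1$, the last period before $A$, and Proposition 4.2(ii). \hb

\medskip
{\bf Proof of Theorem 1.3.} Suppose that $\J(\Sigma)$ is finite. A closed characteristic with $e(x)\le4<2n$ is not elliptic and has at most one rotation number. This contradicts Proposition 5.1. \hb

\medskip
{\bf Proof of Theorem 1.2.} Take $d\in{\cal R}$ large. If $x_i$ is not elliptic, it has at most $n-2$ rotation numbers, and the $\ep_{i,j}$ take both signs. So (\ref{2.3}) gives $|\mu(x_i^{k_i})-d|\le n-4$. By Lemma 2.2, the four numbers $d\pm(n-1)$, $d\pm(n-3)$ are the indices of $x_i^{k_i}$ for four different values of $i$. These four $x_i$ are therefore elliptic. \hb

\medskip
{\bf Proof of Theorem 1.1.} Let $n=4$. By Theorem 1.2 and Theorem 2.1(v), the four non-alternating closed characteristics $x_1,\dots,x_4$ are elliptic, and there is at most one other. Suppose there is another one, and call it $x_0$. It is alternating, hence not elliptic. By Proposition 5.1 it has exactly two rotation numbers, and $\mu(x_0^{k_0})=d$ for large $d\in{\cal R}$. By Theorem 2.1(iv), two of the periods $k_i\tau_i$, $1\le i\le4$, are smaller than $k_0\tau_0$ and two are larger. We show that this is impossible.

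{\bf Step 1.} {\it Resonance relations.} Put $a_i=1/\tau_i$ for $1\le i\le4$, and $b=1/(2\tau_0)$. The number of good iterates of period at most $t$ is
$$\nu(t)=\sum_{j=1}^4\lfloor ta_j\rfloor+\lfloor2tb\rfloor-\lfloor tb\rfloor .$$
By Theorem 2.1(ii) and (iv), a good iterate of period $t$ has index $3+2\nu(t)$. A bad iterate of period $t$ has even index, lying between $3+2\nu(t)$ and $5+2\nu(t)$, so its index is $4+2\nu(t)$. Thus for all $k\ge1$ and $1\le i\le4$,
\begin{eqnarray*}
\mu(x_i^k)&=&3+2k+2\sum_{j\ne i}\lfloor ka_j/a_i\rfloor+2\lfloor2kb/a_i\rfloor-2\lfloor kb/a_i\rfloor,\\
\mu(x_0^k)&=&4+k+2\sum_{j=1}^4\lfloor ka_j/2b\rfloor .
\end{eqnarray*}
Compare these formulas with (\ref{2.1}) and apply Lemma 2.3. For $x_i$, the five numbers $a_j/a_i$ $(j\ne i)$, $2b/a_i$, $-b/a_i$, together with the negatives of the three rotation numbers, split into pairs with integer sum. So two of the five are paired with each other. For $x_0$, two of the four numbers $a_j/2b$ are paired with each other in the same way. We obtain:

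\smallskip
$(R_i)$ two of the numbers $a_j$ $(j\ne i)$, $2b$, $-b$ have their sum in $a_i\Z$;

$(R_0)$ two of the numbers $a_j$ have their sum in $2b\Z$.

\smallskip
{\bf Step 2.} {\it Passing to the plane.} Fix a large $d\in{\cal R}$, and put $\delta_i=da_i-k_i$, $\delta_0=db-k_0/2$. These numbers tend to $0$ as $d\to\infty$. So each of the finitely many integer relations above also holds with $\delta_i,\delta_0$ in place of $a_i,b$. The relations therefore hold for the vectors
$$A_i=(a_i,\eta_i),\quad\eta_i=\delta_i-a_i\delta_0/b,\qquad B=(b,0).$$
The slope of $A_i$ is $\eta_i/a_i=k_0\tau_0-k_i\tau_i$. After renumbering,
$$\eta_1/a_1>\eta_2/a_2>0>\eta_3/a_3>\eta_4/a_4 .$$
These conditions are symmetric under changing the signs of the $\eta_i$ and reversing the numbering. We use repeatedly that a positive combination of two of the five vectors has slope strictly between their slopes. Below, $M,M',m,m',L$ denote positive integers.

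Relation $(R_0)$ reads
\begin{equation}\label{5.1}
A_p+A_q=2LB,\qquad p\in\{1,2\},\ q\in\{3,4\}.
\end{equation}
In $(R_2)$, the relation $A_j=B+MA_2$ is excluded by the slopes, and $B=A_j+MA_2$ requires $a_2<b$. Hence
\begin{equation}\label{5.2}
a_2\ge b\ \Longrightarrow\ A_1+A'=MA_2\ \hbox{ for some }A'\in\{2B,A_3,A_4\}.
\end{equation}
Since $A_1$ has the largest slope, $(R_1)$ says that either $A_2=B+M'A_1$, or $B=A_j+mA_1$ with $j\in\{3,4\}$. In the first case $a_2>b$, and the second coordinate of (\ref{5.2}) forces $A'=2B$ and $M=M'=1$. Then $A_1+2B=A_1+B$, which is absurd. By this argument and its mirror image,
\begin{equation}\label{5.3}
B=A_j+mA_1=A_{j'}+m'A_4,\qquad j\in\{3,4\},\ j'\in\{1,2\}.
\end{equation}

{\bf Step 3.} {\it The contradiction.} By (\ref{5.3}) we have $a_1,a_4<b$, while by (\ref{5.1}) one of $a_p,a_q$ is at least $b$. By symmetry we may assume $p=2$ and $a_2\ge b$. Then $j'=1$, that is,
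$$A_1=B-m'A_4.$$
If moreover $j=4$, then $m=m'=1$, because $A_1$ and $A_4$ are linearly independent. In (\ref{5.2}) we cannot have $A'=A_4$: since $a_1+a_4\le b\le a_2$, this would force $A_2=B$.

Suppose that $q=4$, so that $A_2=2LB-A_4$. If $A'=2B$, comparing the coefficients of $B$ in (\ref{5.2}) gives $3=2LM$, which is impossible. If $A'=A_3$, then
$$A_3=(2LM-1)B+(m'-M)A_4.$$
As $\eta_3<0$, we get $m'>M$ and $a_3>b$. Hence $j=4$ and $m'=1$, which contradicts $m'>M$.

Suppose that $q=3$. The lattice $\Lambda=2\Z B+\Z A_3$ contains $A_2$ by (\ref{5.1}) and $A_1$ by (\ref{5.2}), but it does not contain $B$. So $j\ne3$ in (\ref{5.3}). Hence $j=4$, $B=A_1+A_4$ and $A_4\in B+\Lambda$. The two vectors in $(R_3)$ have their sum in $\Lambda$. So they are either $A_4$ and $-B$, with sum $-A_1$, or two of $A_1,A_2,2B$. In both cases the sum has positive slope, so it is not a multiple of $A_3$.

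Thus $x_0$ does not exist, and $\J(\Sigma)$ consists of the four elliptic closed characteristics $x_1,\dots,x_4$. \hb

\end{document}
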